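\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\title{An Almost-Linear Time Algorithm for Path Packing\\ in Group-Labelled Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  In the non-zero $A$-path packing problem, the edges of a graph are labelled by an arbitrary group, and one seeks as many vertex-disjoint paths between terminals as possible, each with a product of labels other than the identity.
  The problem contains Mader's $\cS$-path packing, and hence non-bipartite matching.
  Its known reduction to linear matroid parity covers only special groups.

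  This paper presents a Las Vegas algorithm that runs in expected $m^{1+o(1)}$ time on a graph with $n$ vertices and $m$ edges, for every group.
  The previous bound was $O(n^5)$.
  The algorithm also solves Pap's more general problem of packing non-returning paths, together with its edge-disjoint and half-integral versions.
  It represents a partial packing as an assignment in a bipartite graph, and it steers a blossom search by a fractional assignment maintained with minimum-ratio cycles.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges.
We allow parallel edges, but no loops or isolated vertices.
A group $\Gamma$ acts from the right on a set $\Omega$ of \emph{labels}.
Each edge $e=uv$ has \emph{gains} $\gamma(u,e)=\gamma(v,e)^{-1}\in\Gamma$, and traversing $e$ from $u$ \emph{carries} a label $a$ to $a\gamma(u,e)$.
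A set $T\subseteq V$ of $k$ \emph{terminals} is given, with a label $\theta(t)$ for each $t\in T$.
A walk from a terminal $s$ to a terminal $t$, with no terminal in its interior, is \emph{non-returning} if it carries $\theta(s)$ to a label other than $\theta(t)$.
A \emph{packing} is a set of vertex-disjoint non-returning paths.
The problem is to find a packing of maximum size.

This formulation is due to Pap~\cite{pap07,pap08}.
When all gains are trivial, the labels partition $T$ into a family $\cS$ of blocks, and we obtain the $\cS$-path packing problem of Gallai~\cite{gallai} and Mader~\cite{mader}.
When $\Omega=\Gamma$ and all terminals are labelled by the identity, we obtain the non-zero $A$-path packing problem of Chudnovsky et al.~\cite{cgggls}.
For example, $\Gamma=\mathbb{Z}_2$ gives the packing of paths of odd length.

For Mader's problem, Iwata and Kinoshita~\cite{ik} gave a deterministic $O(mnk)$-time algorithm, and Cheung, Lau, and Leung~\cite{cll} gave a randomized $O(n^\omega)$-time algorithm, where $\omega$ is the matrix multiplication exponent.
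Both use a reduction to linear matroid parity, which extends only to groups with a suitable two-dimensional representation~\cite{yamaguchi}.
For arbitrary groups, the best published bound that we know of is $O(n^5)$, due to Chudnovsky, Cunningham, and Geelen~\cite{ccg}.

We show that the general problem can be solved in almost-linear time.
We assume that a group operation, an application of a group element to a label, and a comparison of two labels in a fixed linear order each take constant time.
Arithmetic on flow values is also counted at unit cost. These values lie between $m^{-O(1)}$ and $2$.

\begin{theorem}\label{thm:main}
  There is a randomized algorithm that always returns a maximum packing of non-returning paths and runs in expected $m^{1+o(1)}$ time.
\end{theorem}

\begin{corollary}\label{cor:variants}
  The following can be found in expected $m^{1+o(1)}$ time:
  \begin{enumerate}[label={\rm(\alph*)},nosep]
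    \item a maximum family of non-returning walks that uses each edge at most once in total;
    \item a maximum family of non-returning walks that visits each vertex at most twice in total.
  \end{enumerate}
\end{corollary}

A blossom search is slow when one augmentation destroys a large explored region, which must then be explored again.
Our search grows only where the uncovered terminals can supply a prescribed amount of flow per explored edge.
The volume destroyed by an augmentation is then small in an amortized sense.
The one substantial result that we use without proof is the dynamic minimum-ratio cycle data structure of Chen et al.~\cite{cklmp}.
We do not obtain a deterministic algorithm, and we do not treat edge costs or capacities given in binary.

\subsection{Related work}

\paragraph{Algebraic algorithms}
Lov\'asz~\cite{lovasz} solved Mader's problem by matroid matching, and Schrijver~\cite{schrijver} gave a linear representation for this reduction.
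Matroid parity has recently been accelerated by Hamada and Iwata~\cite{hi} for linear matroids and by Terao~\cite{terao} for graphic matroids.
We do not use matroid parity.

\paragraph{Combinatorial algorithms}
Our blossoms descend from those of Edmonds~\cite{edmonds}.
They correspond to the critical components in the structure theorems of Seb\H{o} and Szeg\H{o}~\cite{ss} and of~\cite{ccg}, and in the algorithm of Pap~\cite{pap08}.
The upper bound in Lemma~\ref{lem:dual} is a form of the easy direction of the min-max theorems in~\cite{mader,cgggls,pap07}.

\paragraph{Non-bipartite matching}
The $O(m\sqrt n)$ bound of Micali and Vazirani~\cite{mv} was improved in 2026 to $n^{2+o(1)}$ by Li, Li, and Zhang~\cite{llz}, and to $m^{1+o(1)}$ by a Monte Carlo algorithm of OpenAI~\cite{openai}.
The latter is the closest work to ours, and our overall plan is the one found there.
Blossoms form one side of a bipartite graph, a fractional assignment certifies a Hall surplus proportional to volume, a logarithmic objective is optimized by minimum-ratio cycles as in~\cite{cklpps}, and the search grows only where there is slack.

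That algorithm works on graphs of maximum degree three and has no labels.
In path packing, a vertex can be reached with many labels, and a label must be preserved along a path.
Section~\ref{sec:reduce} develops the structure that makes this situation bipartite.
We also replace the hierarchy of fractional assignments in~\cite{openai} by a single penalized flow.
Our subroutines adapt the local search of Chechik et al.~\cite{chilp}, the random walks of Goel, Kapralov, and Khanna~\cite{gkk}, and the region growing of Leighton and Rao~\cite{lr}.

\paragraph{Variants of the problem}
With distinct terminal labels and trivial gains, Corollary~\ref{cor:variants}(a) solves the edge-disjoint $T$-paths problem, for which Iwata and Yokoi~\cite{iy} gave an $O(m^2)$-time algorithm.
Part (b) is the half-integral packing problem that underlies the parameterized algorithms of Iwata, Yamaguchi, and Yoshida~\cite{iyy}, who spend linear time per augmentation.

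\section{Reduction to bipartite assignment}\label{sec:reduce}

Attach a new leaf to each terminal $t$ by an edge of trivial gain, and let this leaf replace $t$ as a terminal with label $\theta(t)$.
A non-returning path in the new graph splits at the old terminals into subpaths, at least one of which is non-returning in the old graph.
Hence the optimum is unchanged, and we assume from now on that every terminal is a leaf.
We also assume that $m$ exceeds a suitable constant.

\subsection{States}

A \emph{source} is a pair $(v,a)\in V\times\Omega$.
It gives each vertex on a path starting at $v$ the label to which the path carries $a$.
We use two kinds of \emph{pieces}, either of which may consist of a single vertex.
\begin{itemize}[nosep]
  \item An \emph{arm} is a path with a source at its first vertex. Its last vertex is its \emph{tip}.
  \item A \emph{bridge} is a path with a source at each end, such that the two sources give different labels to one vertex, and hence to every vertex.
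\end{itemize}

A \emph{state} has a set of pieces, a set of \emph{neutral} vertices, and a set of \emph{hubs}.
The pieces avoid the neutral vertices and are vertex-disjoint, with one exception: a hub is the common tip of several arms, called its \emph{feeders}, which give it pairwise different labels.
For each terminal $t$, the pair $(t,\theta(t))$ is the source of a piece, and there is no other source at $t$.
The remaining sources are called \emph{entries}.
A vertex is \emph{free} if it is not neutral and lies on no piece.

The arms other than feeders, together with the neutral vertices, are partitioned into \emph{blossoms}.
The tips of the arms of a blossom are its \emph{pins}, and each pin has the label given by its arm.
A blossom is \emph{trivial} if it has one arm and no neutral vertex.
A pin with label $a$ is called an \emph{$a$-outlet}, and it keeps this status if it later becomes neutral in a larger blossom.

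To \emph{open} a blossom at a pin or neutral vertex $z$ is to extend its arms by vertex-disjoint paths through its neutral vertices, so that one arm has tip $z$ and the others are joined in pairs into bridges.
The unused neutral vertices become free, and the blossom ceases to exist.
The opening \emph{delivers} the label that the remaining arm gives to $z$.
Every blossom will have the following properties.
\begin{enumerate}[label={\rm(B\arabic*)},nosep]
  \item It can deliver $a$ at each of its $a$-outlets.\label{B1}
  \item At each neutral vertex and for each $c\in\Omega$, it can deliver a label other than $c$.\label{B2}
\end{enumerate}
These properties depend on the arms only through the pins and their labels.
They imply that the number of pins is odd.
Opening a feeder simply leaves its arm as it is.

A state also has a bipartite multigraph $H$.
Its \emph{outer nodes}, forming the set $X$, are the blossoms and the feeders.
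Its \emph{inner nodes}, forming the set $Y$, are the entries, with demand $d(y)=1$, and the hubs, with demand $d(y)=2$.
There are four kinds of edges.
\begin{itemize}[nosep]
  \item Each arm whose source is an entry has an \emph{own edge}, from its outer node to that entry.
  \item Each feeder has a \emph{feeder edge} to its hub.
  \item A \emph{step edge} along $e=uv$ joins a blossom with $a$-outlet $u$ to the entry $(v,a\gamma(u,e))$.
  \item A \emph{hub edge} along $e=uv$ joins a blossom with neutral vertex $u$ to the hub $v$.
\end{itemize}
Edges of the first two kinds are always present. The others are added by the search.
We write $N(\cdot)$ for neighborhoods in $H$, and $d(J)=\sum_{y\in J}d(y)$, with the same convention for other functions.

Finally, a state has an \emph{assignment} $M$, which is a set of edges of $H$ with exactly $d(y)$ edges at each $y\in Y$ and at most one edge at each outer node.
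Nodes joined by an edge of $M$ are \emph{mates}.
An outer node without a mate is \emph{exposed}.
Feeders are never exposed.

To \emph{freeze} an inner node $y$, we delete $y$ and its mates from $H$ and change the pieces as follows.
\begin{itemize}
  \item If $y$ is an entry assigned by an own edge, we open its mate at the tip of the corresponding arm.
  We then free the vertices of that arm, except for a hub at its tip.
  \item If $y$ is an entry assigned by a step edge along $uv$, we open its mate at $u$ by \ref{B1}.
  We join the resulting arm through this edge to the piece with source $y$.
  If they are the same piece, we free its vertices instead.
  \item If $y$ is a hub, we open its two mates so that two arms reach $y$ with different labels, and join these arms into a bridge.
  This is possible by \ref{B2} and the distinctness of the labels of feeders.
  Every other feeder of $y$ is assigned by its own edge.
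  If it consists of $y$ alone, we freeze its entry.
  Otherwise we remove $y$ from it, which makes it a trivial blossom.
\end{itemize}
An arm that receives a new entry as its source also receives a new own edge.
The result is again a state, with the same number of exposed nodes.

\begin{lemma}\label{lem:restore}
  A state yields a packing that misses exactly $|X|-d(Y)$ terminals.
\end{lemma}

\begin{proof}
  Freeze all inner nodes, and open each of the $|X|-d(Y)$ exposed blossoms at a pin.
  Now all sources are terminals.
  The bridges form a packing, which misses only the sources of the remaining arms.
\end{proof}

\subsection{Conflicts}

A \emph{conflict} is an edge $u_1u_2$ of $G$ such that $u_1$ and $u_2$ are pins or neutral vertices of distinct blossoms $x_1$ and $x_2$.
If both are pins, we also require that the edge does not carry the label of $u_1$ to that of $u_2$.
By \ref{B1} and \ref{B2}, we can \emph{join along the conflict}, that is, open both blossoms so that the two resulting arms and the edge form a bridge.
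If $x_1$ and $x_2$ are exposed, this reduces $|X|-d(Y)$ by two, and we call it an \emph{augmentation}.

We say that $H$ has \emph{positive surplus} if $|N(J)|>d(J)$ for every nonempty $J\subseteq Y$.
A set $J\subseteq Y$ is \emph{tight} for the conflict if $|N(J)|=d(J)+1$ and $x_1,x_2\in N(J)$.
It is \emph{critical} if in addition the following holds.
\begin{enumerate}[label={\rm(C)},nosep]
  \item For every $y\in J$, the nodes of $N(J)\setminus\{x_1,x_2\}$ can be assigned to $J$ so that $y$ is short by one and all other demands in $J$ are met.\label{C}
\end{enumerate}

We \emph{contract} a critical set $J$ as follows.
A piece all of whose sources are in $J$ is \emph{swallowed}, and its vertices other than hubs become neutral.
A bridge with exactly one source in $J$ is \emph{converted} into an arm whose tip is the vertex of that source.
A hub in $J$ becomes neutral if all its feeders are swallowed.
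Otherwise it becomes a pin, namely the tip of its remaining feeder.
The new blossom consists of the remaining arms of $N(J)$, the converted bridges, the neutral vertices of $N(J)$, and the new neutral vertices.

In $H$, we delete $J$, merge $N(J)$ into one node, and add the own edges of the converted bridges.
Exactly one node of $N(J)$ had no mate in $J$, and the new blossom inherits its mate, if any.

\begin{lemma}\label{lem:blossom}
  If $H$ has positive surplus and $J$ is critical, then the contraction is well defined and the new blossom satisfies \ref{B1} and \ref{B2}.
\end{lemma}

\begin{proof}
  Call the nodes of $N(J)$ \emph{children}.
  A feeder among the children differs from $x_1$ and $x_2$, so it is used in every assignment in \ref{C}.
  If its hub were not in $J$, its only neighbor in $J$ would be its entry, and this entry could not be left short.
  Similarly, leaving a hub of $J$ short shows that at most one of its feeders has its source outside $J$.
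  Thus the contraction is well defined.

  To open the new blossom at $z$, we cut each of its arms back to its pin and regard the pin, with its label, as a source outside $J$.
  A converted bridge then becomes a bridge on one vertex.
  We open the children and freeze nodes of $J$ according to a suitable assignment within $J\cup N(J)$.
  Freezing frees only arms whose source is in $J$, so each pin remains the source of a piece.
  It therefore suffices to end with no source in $J$, one arm with the required tip and label, and otherwise only bridges.
  For a request of type \ref{B2}, let $c$ be the label to avoid.
  \begin{enumerate}
    \item Suppose that the request is an instance of \ref{B1} or \ref{B2} for a child $x$.
    By positive surplus and Hall's theorem, $N(J)\setminus\{x\}$ can be assigned to meet all demands of $J$.
    Open $x$ as requested and freeze $J$.

    \item Suppose that $z$ lies on a swallowed arm, is not a hub, and has a label other than $c$.
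    Proceed as in case 1 with the child $x$ that contains this arm.
    Open $x$ at the tip, and shorten the arm to end at $z$ before freezing $J$.

    \item Suppose that $z$ is the tip of a converted bridge, lies on a swallowed bridge, or receives the label $c$ from a swallowed arm.
    Choose a source $y\in J$ of this piece, one that gives $z$ the label $c$ if there is one.
    Use \ref{C} to leave $y$ short, join along the conflict, and freeze $J\setminus\{y\}$.
    No child remains, so $y$ is now the source of a bridge, which begins with the original piece.
    Remove the source $y$ and the vertices preceding $z$.
    What remains is an arm with tip $z$, whose label at $z$ differs from the one given by $y$.
    If the original piece was a bridge, this label is the one given by its other source.

    \item In the remaining cases, $z$ is a hub of $J$ that either becomes a pin or has no feeder with label $c$.
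    Use \ref{C} to leave $z$ short, join along the conflict, and freeze $J\setminus\{z\}$.
    If $z$ becomes a pin, its only mate is its remaining feeder, as required.
    Otherwise the mate is a feeder with a label other than $c$, or a blossom that brings such a label to $z$ by \ref{B2}.\qedhere
  \end{enumerate}
\end{proof}

A blossom can also \emph{absorb} a free vertex $v$ adjacent to one of its neutral vertices $u$, by making $v$ neutral.
Property \ref{B2} for $v$ follows from \ref{B2} for $u$.

\subsection{An upper bound}

Let $u$ be a pin or neutral vertex of a blossom $x$, and let $e=uv$.
If $u$ is a pin, let $b$ be the label to which $e$ carries the label of $u$.
The pair $(u,e)$ is \emph{settled} if one of the following holds.
\begin{enumerate}[label={\rm(S\arabic*)},nosep]
  \item The vertex $u$ is a pin, and either $x$ has a step edge along $e$ to $(v,b)$, or $v$ is a terminal with $\theta(v)=b$.\label{S1}
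  \item The vertex $u$ is neutral, and $x$ has a hub edge along $e$.\label{S2}
  \item The vertex $v$ is a pin or neutral vertex of $x$. If $u$ and $v$ are both pins, the label of $v$ is not $b$.\label{S3}
\end{enumerate}
An outer node is \emph{closed} if each of its arms is a single vertex and all such pairs $(u,e)$ are settled.

\begin{lemma}\label{lem:dual}
  If all nodes of $X'\subseteq X$ are closed, every packing misses at least $|X'|-d(N(X'))$ terminals.
\end{lemma}

\begin{proof}
  Fix a packing.
  Call $(v,a)$ \emph{reached} if some path of the packing, traversed from one of its ends $s$, carries $\theta(s)$ to $a$ at $v$, and every vertex before $v$ is a pin of a node in $X'$ whose label agrees with the carried one.
  The two directions of a non-returning path carry different labels, so $(v,a)$ is reached in at most one direction.
  We charge each $x\in X'$ to a missed terminal or to a neighbor in $H$.

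  If some source of $x$ is not reached, we charge $x$ to that source.
  It is either a missed terminal or an entry adjacent to $x$.
  If $x$ is a feeder whose source is reached, we charge it to its hub.

  Now let $x$ be a blossom all of whose sources are reached.
  From each pin, follow its path onward in the direction in which it is reached.
  Since the path is non-returning, the pin is not its last vertex, and the terminal alternative in \ref{S1} does not occur.
  If the first edge satisfies \ref{S1}, we charge $x$ to the corresponding entry, which is reached.
  Otherwise we continue through neutral vertices of $x$ until we meet a hub edge or another pin of $x$.
  In the former case we charge $x$ to the hub.
  In the latter case, \ref{S3} shows that the second pin is not reached in our direction, so it is reached in the opposite one.
  If no pin led to a charge, the pins would thus be paired, which is impossible because their number is odd.
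  We keep one charge for $x$.

  A missed terminal or an entry that is not reached is charged only by the node containing its arm.
  A reached entry is charged only by the node containing the preceding vertex of the path.
  A hub is charged at most once for each of the at most two edges of the packing incident to it.
  The bound follows.
\end{proof}

\section{Revisiting the minimum-ratio cycle method}\label{sec:revisit}

The following is the fully dynamic minimum-ratio cycle data structure of~\cite[Theorem~3.5]{cklmp}, combined with dynamic trees for storing the flow as in Section~3 of that paper.

\begin{proposition}[\cite{cklmp}]\label{prop:mrc}
  There are $\kappa=m^{-o(1)}$ and a deterministic data structure with the following properties.
  It maintains a directed graph with $O(m)$ nodes and arcs, in which each arc $e$ has a flow value $f_e$, a length $\ell_e\in[m^{-O(1)},m^{O(1)}]$, and a gradient $g_e$ with $|g_e|\le m^{O(1)}$.
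  For a given $\eta=\Theta(\kappa)$, after $m^{1+o(1)}$ preprocessing time, it supports each of the following operations in amortized $m^{o(1)}$ time.
  \begin{enumerate}[label={\rm(\alph*)},nosep]
    \item Insert an arc, delete an arc, or read the flow value of an arc.
    \item Either certify that $g^\top\delta\ge-\frac14\sum_e\ell_e|\delta_e|$ for every circulation $\delta$, or add to $f$ a circulation $\delta$ with $\sum_e\ell_e|\delta_e|\le\eta$ and $g^\top\delta\le-\kappa\eta$.
    In the latter case, report a set of arcs that includes every arc whose flow has changed by more than $\eta/\ell_e$ since it was inserted or last reported.
  \end{enumerate}
\end{proposition}

Our algorithm works in phases, each with an integer parameter $\Delta=O(m)$.
We set
\begin{align*}
  \Lambda=\lceil C_3\ln m\rceil,\qquad p_0=\Delta\Lambda^2,\qquad R=C_1p_0,\qquad P=C_2R.
\end{align*}
Together with a further constant $C_0$, the constants are chosen sufficiently large in the order $C_0,C_3,C_2,C_1$.
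In particular, $\Lambda\ge\ln P$.

Each outer node $x$ holds \emph{tokens}, and its \emph{load} $w_x$ is $\Lambda$ times their number.
It has one token from its creation and at least one for each incident edge.
Lemma~\ref{lem:size} will show that the number of tokens, and hence the size of $H$, is always $O(m)$.

A \emph{flow} consists of positive numbers $f_e$ for the edges of $H$, a \emph{surplus} $s_x$ for each $x\in X$, and a \emph{reserve} $t_y$ for each $y\in Y$, such that
\begin{align*}
  s_x+\sum_{e\ni x}f_e=1,\qquad t_y+\sum_{e\ni y}f_e=d(y).
\end{align*}
The \emph{price} of $x$ is $p_x=w_x/s_x$.
We measure progress by the potential
\begin{align}\label{eq:potential}
  \Phi=\sum_{x\in X}w_x\ln\frac{p_x}{R}+\sum_{e\in E(H)}\ln\frac{2}{f_e}+\sum_{y\in Y}\Bigl(Pt_y+\ln\frac{2}{t_y}+\Lambda\Bigr).
\end{align}
The terms of the last two sums are nonnegative, and $p_x\ge1$. Hence $\Phi\ge-O(m\Lambda^2)$.

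A flow is \emph{balanced} if all its values are at least $m^{-3}$ and there is $\pi\in\mathbb{R}^{X\cup Y}$ with
\begin{align}\label{eq:balanced}
  \frac{p_x}{2}\le\pi_x\le2p_x,\qquad 0<\pi_x-\pi_y\le\frac{2}{f_e},\qquad 0<P-\pi_y\le\frac{2}{t_y}
\end{align}
for all $x\in X$, all edges $e=xy$, and all $y\in Y$, respectively.
The vector $\pi$ is used only in the analysis.

\begin{lemma}\label{lem:balance}
  There is a subroutine \textproc{Balance} that turns a flow with all values at least $m^{-5}$ into a balanced flow.
  If it changes the potential from $\Phi$ to $\Phi'$, then $\Phi'\le\Phi+1$, and its amortized time is $(\Phi-\Phi'+2)\,m^{o(1)}$.
  It maintains explicit estimates $\bar f_e,\bar t_y,\bar p_x$ that are correct within a factor of two.
  Between calls, each change to a single value or edge takes amortized $m^{o(1)}$ time.
\end{lemma}

\begin{proof}
  Direct the edges from $X$ to $Y$ and add a root $r$.
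  Regard $s_x$ as the flow on an arc from $x$ to $r$, and $t_y$ as the flow on an arc from $r$ to $y$.
  Adding a circulation preserves the flow equations.
  Up to terms independent of the flow, $\Phi=\sum_e(c_ef_e-\omega_e\ln f_e)$ over all arcs, where $c_e\in\{0,P\}$ and $\omega_e\ge1$.

  We minimize $\Psi=\Phi+\sum_e\omega_em^{-10}/f_e$.
  At the start of the call, $\Psi\le\Phi+1$.
  As long as $\Psi$ decreases, the extra terms keep all flow values above $m^{-O(1)}$.
  The gradient of $\Psi$ is $g_e=c_e-\ell_e$, where $\ell_e=\omega_e(1/f_e+m^{-10}/f_e^2)$.
  We store these lengths and gradients in the structure of Proposition~\ref{prop:mrc}, and recompute them for an arc whenever it is reported or changed.
  Since $\ell_e\ge1/f_e$, the flow value used for an arc has relative error $O(\eta)$, and the stored length and gradient have error $O(\eta)\ell_e$.

  The second derivative of $\Psi$ in coordinate $e$ is at most $2\ell_e/f_e$.
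  Hence each step of operation (b) preserves positivity and decreases $\Psi$ by at least $\kappa\eta-O(\eta^2)$.
  This is at least $\kappa\eta/2$ if $\eta$ is a small constant times $\kappa$, which gives the time bound.

  When the certificate is returned, linear programming duality gives $\pi$ with $\pi_r=0$ and $|g_e+\pi_u-\pi_v|\le\ell_e/3$ for every arc $e$ from $u$ to $v$.
  Thus $\pi_x$, $\pi_x-\pi_y$, and $P-\pi_y$ lie between $2/3$ and $4/3$ times the lengths of the corresponding arcs.
  Every node of $H$ is incident to an arc with flow $\Omega(1/m)$, whose length is $O(\Lambda m^2)$.
  It follows that $0<\pi_x\le P+O(\Lambda m^2)$ and $-O(\Lambda m^2)\le\pi_y<P$.
  Consequently all lengths are at most $m^3$, all flow values are at least $m^{-3}$, and $\ell_e=(1+o(1))\omega_e/f_e$.
  This proves \eqref{eq:balanced}.
\end{proof}

An outer node is \emph{cheap} if $\bar p_x\le p_0$, and \emph{expensive} if $\bar p_x>P/C_0$.
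A flow is \emph{robust} if $p_x\le P/2$ and $t_y\le4/P$ for all $x$ and $y$.
A balanced flow without expensive nodes is robust.
Indeed, it has $p_x\le2P/C_0$, and \eqref{eq:balanced} gives $\pi_y\le4P/C_0\le P/2$ because every inner node has a neighbor.
In a robust flow, all $x\in X$ and $y\in Y$ satisfy
\begin{align}\label{eq:net}
  t_y\le s_x/2\qquad\text{and}\qquad s_x-t_y\ge w_x/P.
\end{align}

\begin{lemma}\label{lem:surplus}
  If the flow is robust, then $|N(J)|-d(J)\ge w(N(J))/P$ for every $J\subseteq Y$.
  In particular, $H$ has positive surplus, and every tight set is incident to at most $P$ edges.
\end{lemma}

\begin{proof}
  Summing the flow equations gives $|N(J)|\ge s(N(J))+d(J)-t(J)$.
  The nodes of $J$ have distinct mates in $N(J)$, so \eqref{eq:net} applies.
\end{proof}

We change $H$ and the flow by the following operations.
\begin{description}[leftmargin=1em]
  \item[Link.] Add an edge $xy$ with flow $m^{-5}$, taken from $s_x$ and $t_y$.

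  \item[Grow at $x$.] Add an inner node $y$, add $d(y)$ new outer nodes adjacent to $y$, and add an edge $xy$.
  With $\beta=\Lambda/(4p_x)\le s_x/4$, move $d(y)\beta$ from $s_x$ to the edge $xy$, and put $t_y=1/P$.
  Each new outer node keeps the surplus $\beta+t_y/d(y)$ and sends the rest of its unit to $y$.

  If $d(y)=1$, the operation may also move the outer end of an existing edge $e$ from $x$ to the new outer node $x'$.
  We then add $f_e$ to the flow on $xy$ and subtract it from the flow on $x'y$.
  The edge $xy$ takes over the tokens that $x$ held for $e$.

  \item[Contract $J$.] Delete $J$ and merge $N(J)$, keeping all tokens.
  The new node has surplus $s(N(J))-t(J)$.
  The own edges of converted bridges are added by Link, and they take over tokens of deleted edges.

  \item[Delete a node.] The flow on each incident edge is added to the surplus or reserve of the other end, and the tokens for these edges are removed.
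\end{description}

\begin{lemma}\label{lem:update}
  The potential changes as follows, where {\rm(b)} and {\rm(c)} assume a robust flow.
  \begin{enumerate}[label={\rm(\alph*)},nosep]
    \item Adding a token at $x$ raises $\Phi$ by at most $\Lambda(1+\ln(2p_x/R))$.
    Removing one raises $\Phi$ by at most $\Lambda^2$.
    \item Link and Grow raise $\Phi$ by $O(\Lambda\ln C_2)$.
    They multiply the largest price by $O(1)$ and keep all reserves at most $4/P$.
    \item Contract does not raise $\Phi$.
    \item Deleting an outer node raises $\Phi$ by at most $2P$.
    Deleting an inner node raises it by at most $\Lambda^2$ per removed token.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The derivative of $w\ln(w/(Rs))$ in $w$ is $1+\ln(p/R)$, and a new token at most doubles the price.
  This gives (a), since $p\ge1$ and $\ln R\le\Lambda$.

  For (b), each new term in the last two sums of \eqref{eq:potential} is $O(\Lambda)$.
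  In Grow, lowering $s_x$ by at most $2\beta$ costs at most $4w_x\beta/s_x=\Lambda$.
  A new outer node has at most three tokens and surplus at least $\beta$, so its price is at most $12p_x$.
  If an edge $e$ is moved, the flow on $x'y$ is at least $s_x-\beta-1/P\ge s_x/2$, because $1-f_e\ge s_x$.
  Now (a) bounds the cost of the new tokens.

  For (c), the flow equation of the new node follows from $|N(J)|=d(J)+1$.
  First subtract each $t_y$, for $y\in J$, from the surplus of a mate $x$ of $y$.
  By \eqref{eq:net}, this costs at most $w_xt_y/(s_x-t_y)\le2p_xt_y\le Pt_y$, which is paid by the vanishing term $Pt_y$.
  Merging the outer nodes then does not raise $\Phi$, by the log-sum inequality.
  Each new own edge costs at most $\Lambda$, which is paid by the term $\Lambda$ of the deleted entry of its bridge.

  For (d), deleting $x$ moves at most one unit of flow to reserves, at cost $P$.
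  Dropping its own term costs $w_x\ln(Rs_x/w_x)\le Rs_x\le P$.
  Deleting an inner node drops nonnegative terms and raises surpluses, so only the removal of tokens has a cost.
\end{proof}

\section{Our algorithm}\label{sec:algo}

Algorithm~\ref{alg:main} is the main routine.
Each phase begins by deleting the vertices of degree above $\Delta$, of which there are at most $2m/\Delta$.
In its initial state, the current paths are bridges, and each missed terminal is an exposed trivial blossom with one token and surplus one.
Thus $\Phi\le0$ initially.

\begin{algorithm}[tb]
  \caption{The main algorithm for packing non-returning paths.}\label{alg:main}
  \begin{algorithmic}[1]
    \State $\cP\gets\emptyset$
    \For{$\Delta=1,2,4,\ldots$, up to the first power of two above $3m$}
      \State Let $G_\Delta$ be $G$ without its vertices of degree above $\Delta$.
      \State Drop the paths of $\cP$ that are not in $G_\Delta$, and build the initial state on $G_\Delta$.
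      \Loop
        \State \Call{Balance}{\null}
        \If{some outer node $x$ is expensive}
          \State \Call{Prune}{$x$}
        \ElsIf{some cheap outer node $x$ has a pending task}
          \State \Call{PerformTask}{$x$}
        \Else
          \State \textbf{break}
        \EndIf
      \EndLoop
      \State Let $\cP$ be the packing given by Lemma~\ref{lem:restore}.
    \EndFor
    \State \Return $\cP$
  \end{algorithmic}
\end{algorithm}

\subsection{Performing a task}

The \emph{tasks} of an outer node are to \emph{shorten} each of its arms that has more than one vertex, and to \emph{probe} each pair $(u,e)$, where $u$ is one of its pins or neutral vertices and $e$ is incident to $u$.
When a pin becomes neutral, its probes are replaced by new ones.
A completed probe becomes pending again only if the edge of $H$ that it added is deleted by freezing.

The subroutine \textproc{PerformTask} first gives $x$ a token.
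If the task adds an edge at $x$, the token is held for that edge and is removed when the edge is lost by freezing.
An edge thus accounts for at most two tokens.

Tasks use the following way to \emph{split} a piece at an edge from $v'$ to $v$, directed away from a source $s$ of the piece.
The part from $s$ to $v'$ becomes a new trivial blossom $x'$.
The other part receives a new entry $y$ at $v$, with the label that $s$ gave to $v$.
A step edge joins $x'$ to $y$.
\begin{itemize}
  \item If the piece is an arm, its second part stays in its outer node.
  The split is a Grow at that node, and it moves the old own edge, if any, to $x'$.
  If the old own edge was in $M$, it is replaced there by both own edges.
  Otherwise $x'y$ is added to $M$.
  \item A bridge is split only when the probing node adds a step edge to $y$.
  This is a Grow at the probing node, followed by a Link if $s$ is an entry.
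  The edge $x'y$ is added to $M$.
\end{itemize}

To shorten an arm, we split it at its last edge.
To probe $(u,e)$ with $e=uv$, we apply the first of the following cases that fits.
If $u$ is a pin, $b$ denotes the label carried to $v$.
\begin{enumerate}
  \item \emph{The vertex $u$ is a pin, and a source of a piece through $v$ gives $v$ the label $b$.}
  If $v$ is a terminal, do nothing.
  Otherwise split the piece if necessary so that $(v,b)$ is an entry, and add a step edge to it from $x$.

  \item \emph{The vertex $v$ is free.}
  If $u$ is neutral, absorb $v$.
  Otherwise create a trivial blossom on the single vertex $v$ with entry $(v,b)$, assigned by its own edge, and add a step edge from $x$.

  \item \emph{The vertex $v$ is a hub or lies on a bridge.}
  In the latter case, make $v$ a hub by dividing the bridge at $v$ into two feeders, which become its mates.
  If $u$ is neutral, add a hub edge from $x$.
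  Otherwise create a feeder on the single vertex $v$ with entry $(v,b)$, assigned by its own edge, and add a step edge from $x$.

  \item \emph{The vertex $v$ is neutral or lies on an arm.}
  If $v$ lies on an arm and is not its tip, split the arm at the edge following $v$.
  Now $v$ is a pin or neutral vertex of a blossom.
  If this blossom is $x$, do nothing.
  Otherwise $e$ is a conflict, and we augment or contract according to Lemma~\ref{lem:conflict} below.
\end{enumerate}

Terminals cause no exception.
If a terminal $v$ lies on a piece with another vertex, then its only neighbor $u$ is on that piece.
So $u$ is the tip of an arm starting at $v$, and case 1 applies.
In all other cases a probed terminal is a one-vertex arm.

Apart from the resolution of a conflict, a task consists of $O(1)$ operations Link and Grow.
For instance, in case 3 a new feeder is grown at $x$, and a new hub is grown at that feeder or at $x$.
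We choose $C_0$ so large that the flow remains robust during these operations.

A completed probe is settled for as long as it is not pending.
This needs checking only when a contraction deletes the entry or hub at $v$ to which the probe added an edge.
Then $v$ becomes neutral or a pin of the same blossom.
If it becomes a pin, its label comes from the other source of a bridge or from another feeder, so it is not $b$.
Thus \ref{S3} holds, and \ref{S3} is preserved by later contractions.
Consequently, an outer node with no pending task is closed.

\begin{lemma}\label{lem:size}
  At all times, the inner nodes located at a vertex $v$ are incident to $O(\deg v)$ edges of $H$, and there are $O(m)$ tokens.
\end{lemma}

\begin{proof}
  A vertex that is not a hub has at most two entries.
  Consider a hub $v$ at the start of a task, when $H$ has positive surplus.
  Its feeders with more than one vertex end in distinct edges of $G$.
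  The entry of a one-vertex feeder has a step edge, by positive surplus.
  A vertex is an outlet for only one label, so step edges to different entries at $v$ run along different edges of $G$.
  Hence $v$ has at most $2\deg v$ feeders.
  A task adds $O(1)$ feeders, and no other operation adds any.

  Each entry has at most one own edge and at most one step edge created by a split.
  Every other step edge or hub edge belongs to a probe, and at most two such edges run along each edge of $G$ into $v$.
  This proves the first claim.
  In particular, $H$ has $O(m)$ edges and inner nodes, and $|X|\le d(Y)+k=O(m)$.

  It remains to count the tokens that blossoms keep without a corresponding edge.
  A contraction that deletes an inner node at $v$ makes $v$ a pin or a neutral vertex, and a second such contraction makes it neutral.
  A neutral vertex carries no inner node.
  So the edges deleted by contractions inside the existing blossoms number $O(\deg v)$ for each $v$.
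  The same bound covers the creation tokens of merged nodes, since contracting $J$ merges $d(J)+1$ nodes into one.
  Finally, each pair $(u,e)$ contributes at most two tokens for probes that added no edge.
\end{proof}

\subsection{Resolving a conflict}

\begin{lemma}\label{lem:conflict}
  Given a robust flow and a conflict between $x_1$ and $x_2$, one can do one of the following:
  \begin{enumerate}[label={\rm(\alph*)},nosep]
    \item find a critical set $J$, in time linear in the number of edges incident to $J$;
    \item change $M$ into an assignment that exposes $x_1$ and $x_2$ and no other newly exposed node, in expected time $Pm^{o(1)}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $D(M)$ be the digraph with an arc from each assigned outer node to its mate, and an arc from $y$ to $x$ for each edge $xy$.
  To \emph{switch} along a path that starts at an outer node is to reassign each inner node on the path from its predecessor to its successor.
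  This exposes the first node.
  If the path ends at an exposed node, the result is an assignment.
  If it ends at an inner node, that node is left short by one.
  We measure a search by the number of arcs that it scans at inner nodes.

  Let $M'$ result from a switch starting at $x_1$.
  Suppose that a search from $x_2$ in $D(M')$ is exhausted without finding an exposed node other than $x_1$, and let $J$ be the set of inner nodes found.
  Every node of $N(J)\setminus\{x_1\}$ is assigned to $J$.
  By positive surplus, $x_1\in N(J)$, the set $J$ is tight, and no node of $J$ is short.
  Switching along a path from $x_2$ to any $y\in J$ proves \ref{C}.
  So an exhausted search yields a critical set.

  \emph{Finding a critical set.}
  We run rounds with $q=1,2,4,\ldots$, up to the first power of two that is at least $P$.
  In round $q$, we run a depth-first search from $x_1$ in $D(M)$ for at most $2q+1$ arcs.
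  If it finds an exposed node, we switch along the tree path to that node.
  Otherwise, by positive surplus, it scans all $2q+1$ arcs.
  The inner nodes whose subtrees contain the tails of more than $q$ of these arcs then lie on a single tree path.
  We switch along the tree path to the deepest such node $y^*$.
  In either case we then search from $x_2$ for at most $q$ arcs, and undo the switch.
  The round succeeds if this search is exhausted as above.

  We claim that the round succeeds if some tight set $J^*$ is incident to at most $q$ edges.
  At most one arc of $D(M)$ leaves $K=J^*\cup N(J^*)$.
  If the first search finds no exposed node, it scans more than $q$ arcs outside $K$, all in the subtree below this arc.
  So $y^*$ lies in that subtree.
  A node of $K$ in that subtree has all its descendants in $K$, and therefore $y^*\notin J^*$.
  Thus in either case the switch leaves $J^*$ fully assigned, necessarily to $N(J^*)\setminus\{x_1\}$.
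  The second search then stays in $K$, which proves the claim.

  If $q>1$ is the first successful round, the set found is incident to more than $q/2$ edges, by the claim.
  This gives (a).
  If all rounds fail, they take $O(P)$ time, and by Lemma~\ref{lem:surplus} no tight set exists.

  \emph{Finding an assignment.}
  For any assignment, consider the following random walk, which stops at exposed nodes.
  From a node $x$ with mate $y$, it moves along each edge $e$ at $y$ to the outer end of $e$ with probability $f_e/d(y)$, and stays at $x$ with probability $t_y/d(y)$.
  Let $Q$ be its transition matrix, with zero rows at exposed nodes, and put $\sigma_x=w_x/P$.
  Each $y$ has $d(y)$ mates, so \eqref{eq:net} gives
  \begin{align}\label{eq:column}
    \sum_{x\in X}Q_{xx'}\le1-s_{x'}+\max_{y\in Y}t_y\le1-\sigma_{x'}\qquad(x'\in X).
  \end{align}
  Hence the probability of being at any given node after $j$ steps is at most $(1-1/P)^j$.
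  The expected length of the walk is therefore $O(P\log m)$, from every start.
  A step takes expected $m^{o(1)}$ time: we sample according to the estimates $\bar f$ and $\bar t$, read the exact value, and correct by rejection.

  We run the walk from $x_1$, erase its loops, and switch along it.
  This gives an assignment $M'$ in which $x_1$ is exposed.
  We then search from $x_2$ in $D(M')$ until we find an exposed node other than $x_1$ or have scanned $\lceil2P\rceil$ arcs.
  The search cannot be exhausted, since there is no tight set.
  If it finds such a node, we switch along the search path.

  Otherwise we choose a scanned arc uniformly at random and start the walk for $M'$ at its outer end.
  Since $w_x$ is at least the degree of $x$, this start distribution is at most $\sigma/2$ in every coordinate.
  By \eqref{eq:column} and induction on $j$, every coordinate of $\sigma(I+Q+\dots+Q^j)$ is at most one.
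  Thus the walk ends at $x_1$ with probability at most $1/2$.
  We repeat until it ends elsewhere, append it to the search path, erase loops, and switch.
  This gives (b).
\end{proof}

\subsection{Pruning}

Let the flow be balanced and let $x_0$ be expensive.
For each edge $e=xy$, give the arc from $x$ to $y$ the length $1/\bar f_e$ and the arc from $y$ to $x$ the length zero.
Let $S_\rho$ and $J_\rho$ be the sets of outer and inner nodes within distance $\rho$ from $x_0$, so that $N(J_\rho)\subseteq S_\rho$.
Let $F(\rho)$ be the sum of $\bar f_e$ over the edges from $S_\rho$ to $Y\setminus J_\rho$.

The subroutine \textproc{Prune} runs Dijkstra's algorithm from $x_0$ up to the first radius with $F(\rho)\le w(S_\rho)/P$.
Write $S$ and $J$ for the sets at this radius.
It freezes every inner node that has a mate in $S$.
It also opens each exposed blossom of $S$ at a pin, and keeps the resulting arm as a new exposed trivial blossom.

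\begin{lemma}\label{lem:prune}
  \textproc{Prune} lowers $\Phi$ by at least $w(S)$ and creates $O(w(S))$ new nodes and edges.
  Its search examines only edges that it then deletes.
\end{lemma}

\begin{proof}
  We first show that the search stops at a radius at most $\rho_0=P/(32C_0)$.
  Consider
  \begin{align*}
    U(\rho)=1+\sum_{e=xy:\ x\in S_\rho}\min\bigl\{1,\ \bar f_e\cdot(\rho-\operatorname{dist}(x_0,x))\bigr\}.
  \end{align*}
  This function is nondecreasing, satisfies $U(\rho)\le w(S_\rho)/\Lambda$, and has derivative at least $F(\rho)$ almost everywhere.
  If the search did not stop by $\rho_0$, we would have $U'\ge\Lambda U/P$ on $[0,\rho_0]$.
  Then $U(\rho_0)\ge e^{\Lambda/(32C_0)}$, which contradicts Lemma~\ref{lem:size} when $C_3$ is large.

  By \eqref{eq:balanced}, we have $\pi_{x_0}\ge P/(4C_0)$, and $\pi$ decreases along an arc by at most four times its length.
  So every $x\in S$ has $\pi_x\ge P/(8C_0)$ and $p_x\ge P/(16C_0)$.
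  The flow from $S$ to $Y\setminus J$ is at most $2w(S)/P$.
  Deleting $S$ and $J$ therefore changes $\Phi$ by at most
  \begin{align}\label{eq:gain}
    2w(S)-w(S)\ln\frac{C_2}{16C_0}.
  \end{align}
  Summing the flow equations over $S$ shows that the number of nodes of $S$ without a mate in $J$ is
  \begin{align*}
    h=|S|-d(J)\le s(S)+2w(S)/P\le(16C_0+2)\,w(S)/P.
  \end{align*}

  All further changes are caused by these $h$ nodes.
  An exposed one is replaced by a new blossom with surplus one.
  Each of the others causes an inner node outside $J$ to be frozen.
  If that node is a hub, we also delete its other mate, as well as its remaining one-vertex feeders and their entries.
  These inner nodes are all located at one vertex, so they are incident to $O(\Delta)$ edges by Lemma~\ref{lem:size}.
  Each deleted feeder other than a mate has $O(1)$ tokens and no edge to a surviving node.
  By Lemma~\ref{lem:update}, these deletions cost $O(P+\Delta\Lambda^2)=O(P)$ for each of the $h$ nodes.

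  An arm with its entry in $J$ belongs to a node of $S$.
  Hence only $O(h)$ surviving or new arms need a new own edge.
  Each is added by Link at a cost of $O(\Lambda^2)$, since all prices are $m^{O(1)}$.
  The total further cost is $O(hP)=O(w(S))$, with a constant independent of $C_1$ and $C_2$.
  For large $C_2$, it is outweighed by \eqref{eq:gain} with $w(S)$ to spare.
\end{proof}

\subsection{Restoring a packing}

Let $\nu$ be the maximum size of a packing in $G$.

\begin{proposition}\label{prop:correct}
  The packing obtained at the end of phase $\Delta$ has at least $\nu-3m/\Delta$ paths.
  In particular, Algorithm~\ref{alg:main} returns a maximum packing.
\end{proposition}

\begin{proof}
  At the end of the loop, the flow is balanced and every cheap node is closed.
  For $\tau\in[p_0/8,p_0/4]$, let $X_\tau$ and $Y_\tau$ be the sets of outer and inner nodes with $\pi<\tau$.
  By \eqref{eq:balanced}, all nodes of $X_\tau$ are cheap, $N(X_\tau)\subseteq Y_\tau$, and $s_x\le16w_x/p_0$ for $x\notin X_\tau$.

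  Let $L(\tau)$ be the flow from $X\setminus X_\tau$ to $Y_\tau$.
  Its integral over $\tau$ is at most $\sum_{e=xy}f_e(\pi_x-\pi_y)\le2|E(H)|$.
  So we can choose $\tau$ with $L(\tau)\le16|E(H)|/p_0$.
  Summing the flow equations over $X\setminus X_\tau$ gives
  \begin{align*}
    |X\setminus X_\tau|-d(Y\setminus Y_\tau)\le s(X\setminus X_\tau)+L(\tau)\le\frac{32\,w(X)}{p_0}=O\Bigl(\frac{m}{\Delta\Lambda}\Bigr).
  \end{align*}
  By Lemma~\ref{lem:dual}, every packing in $G_\Delta$ misses at least $|X_\tau|-d(Y_\tau)\ge|X|-d(Y)-m/\Delta$ terminals.
  The packing of Lemma~\ref{lem:restore} misses $|X|-d(Y)$ terminals.
  The optimum in $G_\Delta$ is at least $\nu-2m/\Delta$, and the claim follows.
\end{proof}

\section{Complexity}\label{sec:complexity}

We bound the cost of one phase.
Recall that $P=O(\Delta\Lambda^2)$ and $\Lambda=O(\log m)$.

\begin{lemma}\label{lem:iterations}
  A phase makes at most $8m/\Delta$ augmentations.
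  Its number of iterations, the number of nodes and edges that it creates, and the total decrease of $\Phi$ during \textproc{Balance} are all $O(m\Lambda^2)$.
\end{lemma}

\begin{proof}
  Before the phase, the packing has at least $\nu-6m/\Delta$ paths, by Proposition~\ref{prop:correct} or, in the first phase, because $\nu\le m$.
  At most $2m/\Delta$ paths are dropped.
  Only augmentations change $|X|-d(Y)$, and each adds a path to the packing of Lemma~\ref{lem:restore}.
  This proves the first claim.

  An augmentation deletes two outer nodes, so all augmentations together raise $\Phi$ by at most $4P\cdot8m/\Delta=O(m\Lambda^2)$.
  A task begins with a token at a node of price at most $2p_0$.
  By Lemma~\ref{lem:update}, this token and the rest of the task, apart from an augmentation, change $\Phi$ by at most
  \begin{align*}
    \Lambda\Bigl(1+\ln\frac{4}{C_1}\Bigr)+O(\Lambda\ln C_2)\le-\Lambda,
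  \end{align*}
  as $C_1$ is chosen after $C_2$.
  \textproc{Prune} lowers $\Phi$ by at least $w(S)\ge\Lambda$, and \textproc{Balance} raises it by at most one.
  Since $\Phi$ starts at a nonpositive value and is always at least $-O(m\Lambda^2)$, the number of iterations, the sum of all $w(S)$, and the total decrease during \textproc{Balance} are $O(m\Lambda^2)$.

  Finally, a task creates $O(1)$ nodes and edges, besides at most one own edge for each entry deleted by a contraction.
  \textproc{Prune} creates $O(w(S))$ of them.
\end{proof}

\begin{lemma}\label{lem:paths}
  In one phase, the pieces, blossoms, and pending tasks can be maintained in $m\log^{O(1)}m$ total time.
\end{lemma}

\begin{proof}
  Store each piece as a sequence in a balanced tree that supports splitting, joining, reversal, and products of gains.
  Hubs are stored separately, each with a dictionary of its feeders by label.
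  We can then find the piece through a vertex, and its labels there, in $O(\log m)$ time.
  To swallow or free a piece, we only mark the root of its tree.
  A free vertex is split out of its sequence when it is next used.
  The blossom containing a marked sequence is found by union--find.

  Each contraction or absorption leaves a record.
  For a contraction, the record contains the bipartite graph on $J\cup N(J)$, the conflict, the assignment $M'$ found in Lemma~\ref{lem:conflict}, and pointers to the swallowed pieces and to the records of the children.
  To open a blossom, we first number its tree of records in depth-first order, so that the child containing a requested vertex can be found by binary search.
  We then follow the proof of Lemma~\ref{lem:blossom}.
  At each record, the required assignment is obtained from $M'$ by one search and one switch.
  Each child is opened once, and each node causes $O(1)$ operations on sequences.
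  A record is opened only once, so the total time is $O(\log m)$ per created node, edge, or record.

  The pending probes of a node are kept as a list of cursors into sequences and adjacency lists, together with the probes that have become pending again.
  Lists are concatenated at contractions, and obsolete items are discarded when they are met.
  The long arms of a node are listed in the same way.
  The lists of expensive nodes and of cheap nodes with pending tasks are updated when the estimates change.
  Lemma~\ref{lem:iterations} now gives the bound, except that these last updates are charged to \textproc{Balance}.
\end{proof}

\begin{proposition}\label{prop:time}
  Algorithm~\ref{alg:main} runs in expected $m^{1+o(1)}$ time.
\end{proposition}

\begin{proof}
  There are $O(\log m)$ phases, so consider one of them.
  When outer nodes are merged, we move their edges to the node that has had the most edges attached to it or to its constituents.
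  Each edge is thus moved $O(\log m)$ times.
  By Lemmas~\ref{lem:balance} and~\ref{lem:iterations}, all changes to the flow and all calls of \textproc{Balance} take $m^{1+o(1)}$ time.

  The searches in \textproc{Prune} and in Lemma~\ref{lem:conflict}(a) are charged to the edges that are then deleted.
  Those in Lemma~\ref{lem:conflict}(b) take expected time $(8m/\Delta)\cdot Pm^{o(1)}=m^{1+o(1)}$ in total.
  The data structure of Proposition~\ref{prop:mrc} is deterministic, so its bounds hold whatever the random choices are.
  Lemma~\ref{lem:paths} covers the remaining work, including the final application of Lemma~\ref{lem:restore}.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:correct} and~\ref{prop:time}.

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
  For (a), replace each edge $e=uv$ by two new vertices $e_u,e_v$, joined by an edge with the gains of $e$.
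  If $u$ is a terminal, make $e_u$ a terminal with label $\theta(u)$.
  For each non-terminal $u$, take a Bene\v{s} network~\cite{benes} with trivial gains and at least $\deg u$ inputs and outputs.
  It has size $O(\deg u\cdot\log m)$ and can realize every one-to-one map from inputs to outputs by vertex-disjoint paths.
  Join each $e_u$ to an input and an output of its own.
  A packing in the new graph projects to a family as in (a).
  Conversely, such a family pairs up some of the edges at each non-terminal, and the network routes these pairs disjointly.
  The new graph has $O(m\log m)$ edges, so Theorem~\ref{thm:main} applies.

  For (b), replace each vertex by two copies, and each edge by the four edges between the copies of its ends, keeping gains and terminal labels.
  Packings in the new graph correspond to families as in (b), by assigning the visits of a vertex to its copies.
\end{proof}

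\end{document}
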